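\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,mathtools,amssymb,microtype}
\usepackage[a4paper,margin=25mm]{geometry}
\usepackage[hidelinks]{hyperref}
\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\B}{\mathbb B}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\step}[1]{\par\smallskip\noindent\emph{#1}\ }
\DeclareMathOperator{\dist}{dist}
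\title[A uniform characterization of the Hilbert ball]{A uniform characterization of the Hilbert ball and an application to topological groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We characterize the closed unit ball $B$ of $\ell_2$ as a uniform space.
A metric space is uniformly homeomorphic to $B$ if and only if it is
injective, it embeds uniformly in $\ell_2$, and every uniformly continuous
map from $B$ into it is a uniform limit of uniform embeddings. This is a
uniform counterpart of Toru\'nczyk's characterizations of the Hilbert cube
and of Hilbert space. As an application, we show that the unitary group of
every diffuse finite von Neumann algebra with separable predual is injective
and uniformly homeomorphic to $B$. The same holds for the group of measurable
maps into any nontrivial second countable locally compact group, and in
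particular for the Lebesgue measure algebra.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:introduction}

We consider only Hausdorff uniform spaces, and we give every topological
group its left uniformity. For a metrizable group, this is the uniformity of
any compatible left-invariant metric. Following Isbell~\cite{Isbell61}, call
a uniform space $Y$ \emph{injective} if uniformly continuous maps into $Y$
can always be extended from a uniform subspace to the whole space. The
closed unit ball $B$ of the real Hilbert space $\ell_2$ is a basic example.
We call it the \emph{Hilbert ball}.

Bouziad and Troallic~\cite[Question~6]{BT07} asked whether an injective group
must be functionally balanced, that is, whether its two uniformities admit
the same bounded uniformly continuous real functions. Peng, Xie and
Yang~\cite{PXY26b} recently gave a counterexample. They proved that the
Lebesgue measure algebra $\B$ is injective, and they found a Polish group
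which is uniformly homeomorphic to $\B$ and is not functionally balanced.
Their work raises two further questions. Which of the classical
infinite-dimensional groups are injective, and which uniform spaces arise in
this way?

The topological versions of these questions have been studied at length.
Toru\'nczyk characterized the Hilbert cube~\cite{Tor80} and Hilbert
space~\cite{Tor81} among absolute retracts by approximation properties of maps
into them. Dobrowolski and Toru\'nczyk~\cite{DT81} deduced that a Polish group
which is an absolute retract, and is not locally compact, is homeomorphic to
$\ell_2$. For spaces of measurable maps this conclusion is due to Bessaga and
Pe\l czy\'nski~\cite{BP72}. Contractibility of the unitary group of a
$\mathrm{II}_1$ factor was proved by Popa and Takesaki~\cite{PT93} for McDuff
factors, and by Jekel~\cite{Jekel25} in 2025 for all factors with separable
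predual. These results give no information about uniform structures. On the
uniform side, the balls of many Banach spaces are known to be uniformly
homeomorphic to $B$, by the Mazur map and its extensions;
see~\cite{OS94} and~\cite[Chapter~9]{BL00}, and see~\cite{CWZ26} for recent
work on uniform embeddings of spheres. Those constructions rely on linear
structure. Uniform retracts are treated in~\cite{Isbell61,Melikhov11}, but we
know of no earlier characterization of $B$ among them.

Our first main result answers both questions for two large families of Polish
groups. For a finite von Neumann algebra $M$ with separable predual, let
$U(M)$ be its unitary group with the strong operator topology. The algebra is
\emph{diffuse} if it has no minimal projections; every $\mathrm{II}_1$ factor
is diffuse. For a second countable locally compact group $H$, let $L^0(H)$ be
the group of measurable maps $[0,1]\to H$, modulo null sets, with the topology
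of convergence in measure.

\begin{maintheorem}\label{thm:groups}
\leavevmode
\begin{enumerate}
\item[(a)] Let $M\ne0$ be a finite von Neumann algebra with separable predual.
Then $U(M)$ is injective if and only if $M$ is diffuse. In that case $U(M)$
is uniformly homeomorphic to $B$.
\item[(b)] For every nontrivial second countable locally compact group $H$,
the group $L^0(H)$ is injective and uniformly homeomorphic to $B$.
\end{enumerate}
\end{maintheorem}

In particular, the unitary groups of all $\mathrm{II}_1$ factors with separable
predual are uniformly homeomorphic to one another. Taking $H=\mathbb Z/2$
identifies $\B$, and hence the group of~\cite{PXY26b}, with the Hilbert ball.
Since $H$ is the subgroup of constant maps in $L^0(H)$, part~(b) also
strengthens the Hartman--Mycielski embedding~\cite{HM58} for these groups:
each is a closed subgroup of an injective Polish group. If the two
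uniformities of $H$ differ, then so do those of $L^0(H)$, and $L^0(H)$ is not
functionally balanced~\cite{PXY26a}. Thus every such $H$ gives a negative
answer to the question of Bouziad and Troallic.

Theorem~\ref{thm:groups} rests on the following characterization, which is the
central result of the paper.

\begin{maintheorem}\label{thm:ball}
A nonempty metric space $X$ is uniformly homeomorphic to $B$ if and only if
\begin{enumerate}
\item[(i)] $X$ is injective;
\item[(ii)] $X$ embeds uniformly in $\ell_2$;
\item[(iii)] every uniformly continuous map $B\to X$ is a uniform limit of
uniform embeddings.
\end{enumerate}
\end{maintheorem}

We prove a more general statement, Theorem~\ref{thm:general}, in which the
model is a countable product $E$ of injective balls of a Banach space. When
that Banach space is the real line, the statement is Toru\'nczyk's
characterization of the Hilbert cube. The plan of the proof comes from Hilbert
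cube theory, as presented in~\cite{Edwards80,vanMill89}. We use uniform
versions of Anderson's $Z$-sets~\cite{Anderson67}, Bing's shrinking criterion,
West's theorem on mapping cylinders~\cite{West71}, and Miller's
telescope~\cite{Miller76,West77}. Compactness is not available, and the spaces
of maps involved are not separable. We therefore work with approximate
statements which hold uniformly on all of $E$. For Theorem~\ref{thm:groups} we
also use an idea of~\cite{PXY26b}: the level at which a vector is well
approximated can be chosen at random, with a distribution that depends
uniformly continuously on the vector.

Section~\ref{sec:preliminaries} collects notation and three general lemmas.
Section~\ref{sec:moving} produces homeomorphisms of $E$, and
Section~\ref{sec:approximation} uses them to approximate certain maps by
homeomorphisms. Theorem~\ref{thm:ball} is proved in
Section~\ref{sec:characterization}, and Theorem~\ref{thm:groups} in
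Section~\ref{sec:groups}.

\section{Notation and lifting properties}\label{sec:preliminaries}

\subsection{Spaces and maps}

From now on, a \emph{space} is a nonempty complete metric space of finite
diameter, and a \emph{map} is a uniformly continuous map. The words
\emph{homeomorphism}, \emph{embedding}, \emph{retraction}, \emph{homotopy} and
\emph{contractible} are all meant in the uniform sense, and $X\cong Y$ means
that $X$ and $Y$ are homeomorphic. Finite products carry the maximum metric.
The maps from one space to another form a complete metric space under
$d(f,g)=\sup_yd(fy,gy)$, and limits of maps refer to this metric. We put
$I=[0,1]$, $J=[-1,1]$ and $t_+=\max\{t,0\}$.

Products and retracts of injective spaces are injective. The unit ball of
$\ell_\infty(\Gamma)$ is injective for every set $\Gamma$, and so is the unit
ball of a Hilbert space; see~\cite{Isbell61} and~\cite[Lemma~2.3]{PXY26b}. The
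nearest-point map then shows that every nonempty closed bounded convex subset
of a Hilbert space is injective. An injective metric space, with its metric
truncated at $1$, is a retract of the unit ball of some $\ell_\infty(\Gamma)$.
Hence it is complete and contractible, and every map from it into a normed
space is bounded.

Two sets are \emph{far} if the distance between them is positive. A subset
$D\subseteq Y$ is a \emph{$Z$-set} if $\id_Y$ is a limit of maps whose images
are far from $D$. A map $f$ is an \emph{$\eta$-map} if there is $\delta>0$
such that $d(fy,fy')<\delta$ implies $d(y,y')\le\eta$. The $\eta$-maps form an
open set, and $f$ is an embedding exactly when it is an $\eta$-map for every
$\eta>0$. For $p:Y\to X$, let $\cO(p)$ be the closure of the set of all $ph$,
where $h$ is a homeomorphism of $Y$. Bing's criterion takes the following
form.

\begin{lemma}\label{lem:bing}
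Let $p:Y\to X$ have dense image. Then $p$ is a limit of homeomorphisms if
either of the following holds for every $\eta>0$.
\begin{enumerate}
\item[(a)] The $\eta$-maps are dense in $\cO(p)$.
\item[(b)] The map $p$ is a limit of $\eta$-maps of the form $ph$, with $h$ a
homeomorphism of $Y$.
\end{enumerate}
\end{lemma}
\begin{proof}
Under (a), the embeddings are dense in $\cO(p)$ by Baire's theorem. Each has
dense image, and so is onto by completeness. Assume (b), and fix a
homeomorphism $h_0$. If $ph$ is an $\eta'$-map, then $phh_0$ is an $\eta$-map
provided that $\eta'$ is small enough in terms of $\eta$ and $h_0^{-1}$.
Since $d(phh_0,ph_0)=d(ph,p)$, condition (a) follows.
\end{proof}

\subsection{Fine maps}

A map $f:Y\to X$ is an \emph{$\eps$-equivalence} if there are maps
$f':Y\to X$ and $s:X\to Y$, and a homotopy $(H_u)_{u\in I}$ from $\id_Y$ to
$sf'$, such that
\[
 d(f',f)\le\eps,\qquad d(fs,\id_X)\le\eps,\qquad d(fH_u,f)\le\eps\quad(u\in I).
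\]
It is \emph{fine} if it is an $\eps$-equivalence for every $\eps>0$. A fine map
has dense image. The following facts are immediate from the definition.

Let $f$ be an $\eps$-equivalence. Then so are $f\times\id_Z$, the composite
$fh$ with a homeomorphism $h$, and the composite of $f$ with a projection
$Y\times Z\to Y$ when $Z$ is contractible. Every map $g$ is an
$(\eps+2d(f,g))$-equivalence. In particular, if $p$ is fine, then so is every
member of $\cO(p)$. Finally, a retraction $f$ is fine if there is a homotopy
from the identity to $f$ with $fH_u=f$ for all $u$.

\begin{lemma}\label{lem:lifting}
Let $f:Y\to X$ be a fine map between injective spaces. For every $\eps>0$
there is $\delta>0$ with the following property. If $A$ is a possibly empty
subset of a metric space $Z$, and the maps $a:A\to Y$ and $z:Z\to X$ satisfy
$d(fa,z|_A)\le\delta$, then $a$ extends to $\widetilde a:Z\to Y$ with
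$d(f\widetilde a,z)\le\eps$.
\end{lemma}
\begin{proof}
Embed $X$ isometrically in a ball $K$ of some $\ell_\infty(\Gamma)$, and let
$r:K\to X$ be a retraction. Choose $\delta\le\eps/3$ such that
$d(rv,x)\le\eps/2$ whenever $x\in X$, $v\in K$ and $\norm{v-x}\le3\delta$. Let
$f',s,H$ witness that $f$ is a $\delta$-equivalence, and extend $a$ to
$\bar a:Z\to Y$. Define a homotopy $G:Z\times[0,2]\to Y$ by
\[
 G_u=H_u\bar a\quad(u\le1),\qquad
 G_u=sr\bigl((2-u)f'\bar a+(u-1)z\bigr)\quad(u\ge1).
\]
Put $\lambda(y)=\min\{2,\frac2\delta(d(f\bar ay,zy)-\delta)_+\}$ and
$\widetilde a(y)=G_{\lambda(y)}(y)$. Since $\lambda=0$ on $A$, this map extends
$a$. If $\lambda(y)=2$, then $\widetilde ay=szy$, and the error is at most
$\delta$. Otherwise $d(f\bar ay,zy)<2\delta$. The error is then at most
$3\delta$ if $\lambda(y)\le1$, and at most $\delta+\eps/2$ if $\lambda(y)\ge1$.
\end{proof}

\subsection{Tail weights}

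Let $\Delta$ be the set of probability vectors $(w_l)_{l\ge0}$, with the
$\ell_1$ metric. We shall use without comment that
$\norm{\sqrt w-\sqrt{w'}}_2^2\le\norm{w-w'}_1$. Let
$\mathcal H=\bigoplus_{l\ge1}\mathcal H_l$ be an orthogonal sum of Hilbert
spaces, and let $\beta>0$. For $x=(x_l)\in\mathcal H$, put
$r_l(x)=\sum_{j>l}\norm{x_j}^2$ for $l\ge0$, and
\[
 w_0^\beta(x)=\Bigl(1-\frac{r_0(x)}\beta\Bigr)_+,\qquad
 w_l^\beta(x)=\Bigl(1-\frac{r_l(x)}\beta\Bigr)_+
             -\Bigl(1-\frac{r_{l-1}(x)}\beta\Bigr)_+\quad(l\ge1).
\]
These weights record where the last $\beta$ units of $\norm x^2$ are located.
They are a variant of the level distributions of~\cite[Section~3.3]{PXY26b}.

\begin{lemma}\label{lem:weights}
The function $w^\beta:\mathcal H\to\Delta$ is Lipschitz on bounded sets, and
$w_l^\beta(x)>0$ implies $r_l(x)<\beta$.
\end{lemma}
\begin{proof}
Only the Lipschitz property needs an argument. The vector $w=w^\beta(x)$
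depends only on $h=(\norm{x_l}^2)_l\in\ell_1$, and
$\beta w_l=\min\{h_l,(\beta-r_l)_+\}$ for $l\ge1$. If $h'\ge h$
coordinatewise, then $w_0'\le w_0$ and $\beta(w_l'-w_l)\le h_l'-h_l$. Both
vectors have sum one, so $\norm{w'-w}_1\le2\norm{h'-h}_1/\beta$. Comparison
with the coordinatewise maximum gives this bound for arbitrary $h,h'$.
Finally, $\norm{h-h'}_1\le\norm{x-x'}(\norm x+\norm{x'})$.
\end{proof}

\section{Homeomorphisms of a product of balls}\label{sec:moving}

Fix a real Banach space $V_0$, possibly zero, whose closed unit ball $B_0$ is
injective. Give $V=V_0\oplus\R$ the maximum norm, so that its unit ball is
$B_V=B_0\times J$. Our model space is
\[
 E=B_V^{\N},\qquad d(x,y)=\norm{x-y},\qquad \norm x=\sup_{n\ge1}2^{-n}\norm{x_n}_V.
\]
It is convex and injective, and $E\cong E\times I\cong E\times E\cong E^\N$.
Two points with the same first $n$ coordinates are at distance at most
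$2^{-n}$. Each coordinate has a $J$-component, and separating one of these
from the rest gives a splitting $E=E'\times J$.

All homeomorphisms in the proof of Theorem~\ref{thm:ball} come from the next
result. The \emph{track} of $x$ under a homotopy $F$ is the set
$\{F_ux:u\in I\}$.

\begin{theorem}\label{thm:moving}
Let $D\subseteq E$ be a $Z$-set, let $F:D\times I\to E$ be a homotopy starting
at the inclusion, and let $\eps>0$. There is a homeomorphism $h$ of $E$ such
that
\begin{enumerate}
\item[(a)] $d(h|_D,F_1)\le\eps$;
\item[(b)] if $hy\ne y$, then $y$ and $hy$ both lie within $\eps$ of the track
of a single point of $D$.
\end{enumerate}
\end{theorem}
\begin{proof}
Put $W_m=\{x\in E:\max_{i\le m}\norm{x_i}_V=1\}$. Call a set $D$ \emph{thin} if,
for every $m$, there are homeomorphisms $\Theta$ of $E$, arbitrarily close to
the identity, with $\Theta(D)$ far from $W_m$. We prove the assertion for thin
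sets, and then show that $Z$-sets are thin.

\step{Pushing along paths.}
Let $D$ be thin. By injectivity, extend $F$ to $E\times I$ with $F_0=\id$.
Choose $0<\gamma\le\min\{\eps/8,1/2\}$ such that $d(x,x')\le4\gamma$ implies
$d(F_ux,F_ux')\le\eps/2$ for all $u$. Choose $n$ with $2^{-n}\le\gamma$. Let
$|\cdot|$ be the maximum norm on $V^n$, with unit ball $K$. Write points of $E$
as $(a,b,c)$, where $a,b\in K$ are the first two blocks of $n$ coordinates,
and put $\hat a=(a,0,0)$. Two points whose first blocks differ by at most
$2\gamma$ are at distance at most $\gamma$.

By thinness, there are a homeomorphism $\Theta_1$ with
$d(\Theta_1,\id)\le\gamma$ and a number $0<\theta\le\gamma$ such that
$|a|,|b|\le1-\theta$ on $\Theta_1(D)$. Let $T$ be the radial retraction of
$V^n$ onto $(1-\theta)K$. Let $\lambda:K\to I$ be a map which equals $1$ where
$\dist(\hat a,D)\le3\gamma$ and equals $0$ where $\dist(\hat a,D)\ge4\gamma$.
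For $a\in K$, define the path
\[
 \omega_a(u)=T\bigl(\text{first block of }F_{\lambda(a)u}\,\hat a\bigr)
 \qquad(u\in I).
\]

For $v,w\in V^n$ and $r>0$ with $|w|\le r/2$, consider the map
\begin{equation}\label{eq:bump}
 z\longmapsto z+(1-|z-v|/r)_+\,w .
\end{equation}
It is the identity plus a $\frac12$-Lipschitz map. Hence it is a bi-Lipschitz
homeomorphism of $V^n$, and for fixed $r$ both it and its inverse depend
uniformly continuously on $(v,w)$. It sends $v$ to $v+w$ and fixes every point
outside the open ball of radius $r$ about $v$.

Choose $N$ such that $|\omega_a(\frac kN)-\omega_a(\frac{k-1}N)|\le\theta/2$ for
all $a$ and $k$. Let $g_a$ be the composite, for $k=1,\dots,N$, of the maps
\eqref{eq:bump} with $r=\theta$, $v=\omega_a(\frac{k-1}N)$ and
$v+w=\omega_a(\frac kN)$. Then $g_a$ is a homeomorphism of $K$ which sends
$\omega_a(0)$ to $\omega_a(1)$. It is the identity outside the
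$\theta$-neighbourhood of the path $\omega_a$, and everywhere if
$\lambda(a)=0$. The formula
\[
 g(a,b,c)=\bigl(g_{T(2b)}(a),b,c\bigr)
\]
defines a homeomorphism of $E$.

\step{Recording the starting point.}
Let $\beta>0$ be small. Define a homeomorphism $\Theta_2$ which changes only
the block $b$. It first applies a radial homeomorphism of $K$ taking
$(1-\theta)K$ into $\beta K$, and then the map $b\mapsto b+(1-|b|)a/2$, which
has the form \eqref{eq:bump}. Put $\Theta=\Theta_2\Theta_1$, so that
$d(\Theta,\id)\le2\gamma$, and let $h=\Theta^{-1}g\Theta$.

Let $x\in D$ and $\Theta x=(a,b,c)$. Then $|b-a/2|\le2\beta$ and $Ta=a$. Also
$d(\hat a,x)\le3\gamma$, so $\lambda(a)=1$. If $\beta$ is small enough,
independently of $x$, then $g_{T(2b)}(a)$ is within $\gamma$ of
$g_a(a)=\omega_a(1)$. Hence $d(g\Theta x,F_1\hat a)\le\gamma$, and
$d(hx,F_1x)\le3\gamma+\eps/2\le\eps$. This proves (a).

Suppose that $hy\ne y$. Write $\Theta y=(a,b,c)$ and $a'=T(2b)$. Then
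$\lambda(a')>0$, so $d(\widehat{a'},x)\le4\gamma$ for some $x\in D$. Both $a$
and $g_{a'}(a)$ lie within $\theta$ of the path $\omega_{a'}$. Thus $\Theta y$
and $g\Theta y$ lie within $\gamma$ of the track of $\widehat{a'}$. It follows
that $y$ and $hy$ lie within $3\gamma+\eps/2$ of the track of $x$. This
proves (b).

\step{The sets $W_k$ are thin.}
Since these sets increase with $k$, it suffices to move $W_m$ far from itself
by a small homeomorphism. Let $0<\delta<1$. There is a homeomorphism $\psi$ of
the rectangle $[1-\delta,1]\times J$ which fixes $\{1-\delta\}\times J$
pointwise and maps $\{1\}\times J$ into $[1-\delta,1-\delta/2]\times\{1\}$:
define it on the boundary and extend it conically. Let $a$ denote the block of
the first $m$ coordinates. Let $t$ be the $J$-component of the $l$th
coordinate, where $l>m$ and $2^{1-l}\le\delta$. Where $|a|\ge1-\delta$, apply
$\psi$ to $(|a|,t)$ and keep $a/|a|$ and all other components. Elsewhere use
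the identity. This homeomorphism moves points by at most $\delta$, and
$|a|\le1-\delta/2$ on the image of $W_m$.

\step{Every $Z$-set is thin.}
Let $D$ be a $Z$-set, and fix $m$ and $\delta>0$. Choose $f:E\to E$ with
$d(f,\id)\le\delta$ and $f(E)$ far from $D$. Apply the thin case to $W_m$ and
the linear homotopy from the inclusion to $f|_{W_m}$, with a small tolerance.
We obtain $h$ with $d(h,\id)\le2\delta$ and $h(W_m)$ far from $D$. Then
$h^{-1}(D)$ is far from $W_m$.
\end{proof}

Theorem~\ref{thm:moving} clearly remains true in every space homeomorphic
to $E$.

\section{Uniform approximation by homeomorphisms}\label{sec:approximation}

Call a space $X$ \emph{strongly universal} if every map $E\to X$ is a limit of
embeddings. The aim of this section is the following theorem.

\begin{theorem}\label{thm:approximation}
Let $X$ be injective and strongly universal. Then every fine map $p:E\to X$ is
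a limit of homeomorphisms.
\end{theorem}

Fix $X$ and $p$, and put $\cO=\cO(p)$. All members of $\cO$ are fine, and $\cO$
is closed under composition with homeomorphisms of $E$.

\subsection{Three ways of changing a fine map}

\begin{lemma}\label{lem:steering}
For $q\in\cO$ and $\eps>0$ there is $\delta>0$ such that the following hold for
every $Z$-set $D\subseteq E$ and every $\eta>0$.
\begin{enumerate}
\item[(a)] If $b:D\to E$ and $d(qb,q|_D)\le\delta$, then some homeomorphism $h$
of $E$ satisfies $d(qh,q)\le\eps$ and $d(h|_D,b)\le\eta$.
\item[(b)] If $j:D\to X$ and $d(j,q|_D)\le\delta$, then some homeomorphism $h$
of $E$ satisfies $d(qh,q)\le\eps$ and $d(qh|_D,j)\le\eta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:lifting} to the pair $D\times\{0,1\}\subseteq D\times I$.
For small $\delta$, it gives a homotopy $F$ from the inclusion to $b$ with
$d(qF_u,q|_D)\le\eps/4$ for all $u$. Theorem~\ref{thm:moving}, with a small
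tolerance, gives (a). For (b), halve $\delta$. By Lemma~\ref{lem:lifting} with
$A=\varnothing$, there is $b:D\to E$ with $qb$ arbitrarily close to $j$. Now
apply (a).
\end{proof}

\begin{lemma}\label{lem:zembedding}
Every map $E\to X$ is a limit of embeddings whose images are $Z$-sets.
\end{lemma}
\begin{proof}
For $k\in\N$, consider the maps $j:E\to X$ for which some map $X\to X$, within
$1/k$ of the identity, has image far from $j(E)$. They form an open set. By
Baire's theorem, it is enough to show that this set is dense.

Let $f:E\to X$, and choose $s:X\to E$ with $d(ps,\id)<1/k$. By injectivity,
there is a homotopy $E\times I\to X$ from $f$ to $p$. Since $E\times I\cong E$,
we can approximate it by an embedding. The two ends $j$ and $p'$ of that
embedding have far images. If the approximation is close enough, then $j$ is
close to $f$ and $p's$ is within $1/k$ of the identity.
\end{proof}

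In the next lemma, a homeomorphism $\sigma$ of $J$ acts on $E=E'\times J$
through the second factor.

\begin{lemma}\label{lem:collar}
For $q\in\cO$ and $\eps>0$ there is $\delta>0$ with the following property. Let
$\eta>0$, and let $s:X\to E$ satisfy $d(qs,\id)\le\delta$. Then there are a
splitting $E=E'\times J$, a homeomorphism $g$ of $E$, a number $0<\tau<1$, and
a neighbourhood $\cU$ of $q$ in $\cO$ such that, for all $q_1\in\cU$ and all
homeomorphisms $\sigma$ of $J$, the map $q_2=q_1\sigma^{-1}g^{-1}$ satisfies
\[
 d(q_2,q)\le3\eps,\qquad
 d(y,sq_2y)\le3\eta\quad\text{for }y\in g\bigl(E'\times[-1,-1+\tau]\bigr).
\]
\end{lemma}
\begin{proof}
Take $\delta$ from Lemma~\ref{lem:steering}. Choose $0<\gamma\le\eps$ such that
$d(x,x')\le2\gamma$ implies $d(sx,sx')\le\eta$. Split off the $J$-component of
a coordinate so late that changing it changes $q$ by at most $\gamma$. The face
$E'\times\{-1\}$ is a $Z$-set. Lemma~\ref{lem:steering}(a) gives $g$ with
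$d(qg,q)\le\eps$ which is within $\eta$ of $sq$ on this face. Hence $g$ is
within $2\eta$ of $sq$ on $E'\times[-1,-1+\tau]$ for some $\tau$.

Let $\cU$ be the $\gamma$-ball about $q$. For $q_1\in\cU$ we have
$d(q_1\sigma^{-1},q)\le2\gamma$, and so
$d(q_2,q)=d(q_1\sigma^{-1},qg)\le3\eps$. If $y=gv$ with
$v\in E'\times[-1,-1+\tau]$, then $q_2y=q_1\sigma^{-1}v$ is within $2\gamma$ of
$qv$. Therefore $d(y,sq_2y)\le d(gv,sqv)+\eta\le3\eta$.
\end{proof}

\subsection{Shrinking the fibres}

We use Lemma~\ref{lem:collar} twice. The first use controls the fibres which
meet a given $Z$-set. Say that $q$ is \emph{one-to-one along $D$} if, for every
$\eta>0$, there is $\delta>0$ such that
\begin{equation}\label{eq:along}
 x\in D,\quad y\in E,\quad d(qx,qy)<\delta
 \quad\Longrightarrow\quad d(x,y)\le\eta .
\end{equation}

\begin{lemma}\label{lem:along}
For every $Z$-set $D\subseteq E$, the maps which are one-to-one along $D$ are
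dense in $\cO$.
\end{lemma}
\begin{proof}
For fixed $\eta$, the maps satisfying \eqref{eq:along} for some $\delta$ form an
open set. By Baire's theorem it suffices to approximate a given $q\in\cO$ within
$4\eps$ by a member of $\cO$ which satisfies \eqref{eq:along} with $9\eta$ in
place of $\eta$. We may take $\eta$ so small that $d(y,y')\le5\eta$ implies
$d(qy,qy')\le\eps$.

Let $\delta$ be given by Lemma~\ref{lem:collar}. By Lemma~\ref{lem:zembedding},
there is an embedding $j:E\to X$, arbitrarily close to $q$, whose image $A$ is a
$Z$-set. If $j$ is close enough to $q$, then Lemma~\ref{lem:lifting} extends
$j^{-1}:A\to E$ to a map $s:X\to E$ with $d(qs,\id)\le\delta$. Let $E'\times J$,
$g$, $\tau$ and $\cU$ be as in Lemma~\ref{lem:collar}.

Since $A$ is a $Z$-set, Lemma~\ref{lem:steering}(b) gives $q_1\in\cU$ with
$q_1(E'\times\{1\})$ far from $A$. Hence there are $0<\tau'<1$ and $\beta>0$ such
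that $q_1(E'\times[1-\tau',1])$ is at distance at least $\beta$ from $A$.
Decrease $\beta$ so that $d(x,x')<\beta$ implies $d(sx,sx')\le\eta$. Choose
$\sigma$ mapping $[-1,1-\tau']$ into $[-1,-1+\tau]$, and put
$q_2=q_1\sigma^{-1}g^{-1}$. If $\dist(q_2y,A)<\beta$, then
$g^{-1}y\in E'\times[-1,-1+\tau]$, and so $d(y,sq_2y)\le3\eta$. Since $sj=\id$,
we obtain
\begin{equation}\label{eq:over}
 d(q_2y,jx)<\beta\quad\Longrightarrow\quad d(y,x)\le4\eta\qquad(x,y\in E).
\end{equation}

By Lemma~\ref{lem:lifting}, there is $b:D\to E$ with $d(q_2b,j|_D)\le\beta/4$.
By \eqref{eq:over}, this map is within $4\eta$ of the inclusion. Apply
Theorem~\ref{thm:moving} to the linear homotopy from the inclusion to $b$. We
get $h$ with $d(h,\id)\le5\eta$ and $d(q_2h|_D,j|_D)\le\beta/2$. Put $q_3=q_2h$.
Then
\[
 d(q_3,q)\le d(q_2h,qh)+d(qh,q)\le4\eps .
\]
If $x\in D$ and $d(q_3x,q_3y)<\beta/2$, then $d(q_2hy,jx)<\beta$. By
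\eqref{eq:over}, $d(hy,x)\le4\eta$, and hence $d(y,x)\le9\eta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:approximation}]
Let $q\in\cO$ and $\eps,\eta>0$. By Lemma~\ref{lem:bing}, it suffices to find a
$7\eta$-map in $\cO$ within $3\eps$ of $q$. Since $q$ is fine, there is a map
$s$ to which Lemma~\ref{lem:collar} applies. Let $E'\times J$, $g$, $\tau$ and
$\cU$ be given by that lemma. By Lemma~\ref{lem:along}, some $q_1\in\cU$ is
one-to-one along $E'\times\{1\}$. Below we write $y=(e,t)$ and $y'=(e',t')$.

Choose $\beta>0$ such that $d(gy,gy')\le\eta$ whenever $d(e,e')\le\beta$ and
$|t-t'|\le\beta$. Take a partition $-1=u_0<u_1<\dots<u_{N+1}=1$ of mesh at most
$\beta/2$, with $u_2\le-1+\tau$.

Fix $t^*<1$. If $t$ is near $1$ and $q_1y$ is near $q_1y'$, then $q_1(e,1)$ is
near $q_1y'$, and therefore $y'$ is near $(e,1)$. Thus there is $\gamma>0$ such
that $t\ge1-\gamma$ and $d(q_1y,q_1y')<\gamma$ imply $t'\ge t^*$ and
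$d(e,e')\le\beta$. Applying this repeatedly, we find
$-1=t_0<t_1<\dots<t_{N+1}=1$ and $\delta'>0$ such that, for $2\le k\le N$,
\[
 t\ge t_k,\quad d(q_1y,q_1y')<\delta'
 \quad\Longrightarrow\quad t'\ge t_{k-1},\quad d(e,e')\le\beta .
\]
Decrease $\delta'$ so that $d(x,x')<\delta'$ implies $d(sx,sx')\le\eta$. Let
$\sigma$ be an increasing homeomorphism of $J$ with $\sigma(t_k)=u_k$, and put
$q_2=q_1\sigma^{-1}g^{-1}$.

Suppose that $d(q_1y,q_1y')<\delta'$, with $t\ge t'$. If $t\le t_2$, then
$\sigma y$ and $\sigma y'$ lie in $E'\times[-1,-1+\tau]$. Lemma~\ref{lem:collar}
gives
\[
 d(g\sigma y,g\sigma y')\le6\eta+d(sq_1y,sq_1y')\le7\eta .
\]
Otherwise $t\in[t_k,t_{k+1}]$ for some $2\le k\le N$. Then
$t'\in[t_{k-1},t_{k+1}]$ and $d(e,e')\le\beta$, so
$d(g\sigma y,g\sigma y')\le\eta$. Since $q_2g\sigma=q_1$, the map $q_2$ is a
$7\eta$-map.
\end{proof}

Call a space $Y$ \emph{stable} if $Y\times E\cong E$. A stable space is a retract
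of $E$, and so is injective. If $Y\times E$ is stable, then so is $Y$.

\begin{corollary}\label{cor:stable}
Let $f:Y\to X$ be fine, where $Y$ is stable and $X$ is injective. Then
$f\times\id_E$ is a limit of homeomorphisms. In particular, $X$ is stable.
\end{corollary}
\begin{proof}
The space $X\times E$ is strongly universal. Indeed, given
$(f_1,f_2):E\to X\times E$, replace the coordinates of $f_2(x)$ after the $n$th
by $x_1,x_2,\dots$. Apply Theorem~\ref{thm:approximation} to the fine map
$f\times\id_E$.
\end{proof}

\section{The characterization theorem}\label{sec:characterization}

To apply Theorem~\ref{thm:approximation}, we need a fine map from $E$ onto a
given retract $X$ of $E$. We first treat mapping cylinders, then the cone over
$X$, and finally $X$ itself.

\subsection{Mapping cylinders}

For closed $X\subseteq E$, let $CX=\{(tx,t):x\in X,\ t\in I\}\subseteq E\times I$.
The \emph{mapping cylinder} of $g:E\to Y$ is
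\[
 M(g)=\{(y,0,0):y\in Y\}\cup\{(gz,tz,t):z\in E,\ t\in I\}\subseteq Y\times CE .
\]
Up to homeomorphism, it is unchanged when $g$ is composed on either side with a
homeomorphism. We use the same definition when the domain is $E\times E$.

\begin{lemma}\label{lem:cylinder}
The cone $CE$ is stable. If $Y$ is stable, then $M(g)$ is stable for every map
$g:E\to Y$.
\end{lemma}
\begin{proof}
Given $(z,t)\in E\times I$, retract each coordinate of $z$ radially onto $tB_V$.
This defines a retraction $E\times I\to CE$ which is constant on the segment
from a point to its image. It is therefore fine, and $CE$ is stable by
Corollary~\ref{cor:stable}. Hence $E\times CE$ is stable too.

Suppose that $Y=E$. For $u\in I$ and $(y,tz,t)\in E\times CE$, put
$\ell=\min\{u,t,\norm{gz-y}\}$ and
\[
 H_u(y,tz,t)=\Bigl(y+\ell\,\frac{gz-y}{\norm{gz-y}},\ (t-\ell)z,\ t-\ell\Bigr),
\]
where the point is left fixed if $\ell=0$. For every $\eps>0$, this formula is
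uniformly continuous where $t\ge\eps$, since $z$ is then a Lipschitz function of
the point. Where $t\le\eps$, it moves points by at most $\eps$. So $H$ is a
homotopy. The map $H_1$ retracts $E\times CE$ onto $M(g)$, and $H_1H_u=H_1$. Thus
$H_1$ is fine and $M(g)$ is injective. By Corollary~\ref{cor:stable}, $M(g)$ is
stable.

In general, $M(g)\times E\cong M(g\times\id_E)$, and $g\times\id_E$ is a map
between two copies of $E$. Hence $M(g)\times E$ is stable, and so is $M(g)$.
\end{proof}

\subsection{Retracts are stable}

Let $\rho:E\to X$ be a retraction onto $X\subseteq E$. Then
$(tz,t)\mapsto(t\rho z,t)$ retracts $CE$ onto $CX$, so $CX$ is injective.

For $n\ge0$, put $\phi_n(0)=0$ and $\phi_n(t)=t-k2^{-n}$ for
$k2^{-n}<t\le(k+1)2^{-n}$. The \emph{telescope} $T_n$ consists of the points
\[
 [z,t]=\bigl(t\rho z,\ t,\ \phi_n(t)(z-\rho z)\bigr)\qquad(z\in E,\ t\in I),
\]
with the maximum metric. We omit $n$ from the bracket. Each dyadic interval
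$[a,b]$ of length $2^{-n}$ determines a \emph{segment} of $T_n$. It consists of
the points $[z,t]$ with $a<t\le b$ and their limits $[\rho z,a]$ as
$t\downarrow a$.

Two nearby points in different segments are both near a point common to the two
segments. So a function on $T_n$ is uniformly continuous as soon as it is so on
each segment. On the part $t\ge a+\eps$ of a segment, $z$ is a Lipschitz
function of $[z,t]$. On the remaining part, $[z,t]$ is within $\eps$ of
$[\rho z,a]$. These observations give the uniform continuity of all the maps
defined below.

They also show that the union of the first $k+1$ segments is homeomorphic to
the mapping cylinder of $z\mapsto[\rho z,k2^{-n}]$. Here the target is the union
of the first $k$ segments, or a point if $k=0$. By Lemma~\ref{lem:cylinder} and
induction, every $T_n$ is stable.

\begin{lemma}\label{lem:cone}
The cone $CX$ is stable.
\end{lemma}
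\begin{proof}
For $0\le\theta\le t$, \emph{lower} the point $[z,t]\in T_n$ to
\[
 L([z,t],\theta)=\bigl(\theta\rho z,\ \theta,\ (\phi_n(t)-t+\theta)_+(z-\rho z)\bigr).
\]
This is $[z,\theta]$ if $\theta$ and $t$ lie in the same half-open dyadic
interval, and $[\rho z,\theta]$ otherwise. The function $L$ is uniformly
continuous.

Let $f_n:T_n\to CX$ be given by $f_n[z,t]=(t\rho z,t)$. The homotopy
$L([z,t],(t-u2^{-n})_+)$ ends at $sf_n$, where $s(tx,t)=[x,(t-2^{-n})_+]$. Hence
$f_n$ is a $2^{-n}$-equivalence.

\step{Collapsing every second segment.}
Define $c_n:T_{n+1}\to T_n$ as follows. It fixes the point with $t=0$. If $[a,b]$
is a dyadic interval of length $2^{-n}$ with midpoint $m$, put
\[
 c_n[z,t]=[z,2t-a]\quad(a<t\le m),\qquad
 c_n[z,t]=[\rho z,b]\quad(m<t\le b).
\]
We call the segments over $[a,m]$ and $[m,b]$ \emph{lower} and \emph{upper},
respectively. The map $c_n$ takes each lower segment homeomorphically onto the
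segment of $T_n$ over $[a,b]$, and $d(f_nc_n,f_{n+1})\le2^{-n-1}$.

We claim that $c_n$ is fine. Let $0<\eps<2^{-n-1}$. Let $\theta:I\to I$ be the
continuous function which equals $m$ on each $[m,b]$, is the identity on each
$[a+\eps,m]$ and on $[0,\eps]$, and is affine on each $[a,a+\eps]$ with $a>0$.
Then $\theta(t)\le t$, and we can define a homotopy of $T_{n+1}$ by
\[
 H_u[z,t]=L\bigl([z,t],(1-u)t+u\theta(t)\bigr).
\]
If $a<t<a+\eps$, then $c_nH_u[z,t]$ and $c_n[z,t]$ are both within $2\eps$ of
$[\rho z,a]$. At all other points $c_nH_u=c_n$. Thus $d(c_nH_u,c_n)\le4\eps$.

On each segment of $T_n$, let $s$ be the inverse of $c_n$, with values in the
corresponding lower segment, followed by $H_1$. On an upper segment we have
$H_1[z,t]=[\rho z,m]=H_1[\rho z,m]$. This shows that the definitions of $s$ agree
on overlaps, and that $H_1=sc_n$. Since $c_n$ is onto, it follows that
$d(c_ns,\id)\le4\eps$. The claim is proved.

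\step{Passing to the limit.}
Let $\bar f_n:T_n\times E\to CX$ be $f_n$ composed with the projection. By
Corollary~\ref{cor:stable}, there are homeomorphisms
$h_n:T_{n+1}\times E\to T_n\times E$ so close to $c_n\times\id$ that
$d(\bar f_nh_n,\bar f_{n+1})\le2^{-n}$. The maps
\[
 \bar f_nh_{n-1}^{-1}\cdots h_0^{-1}:T_0\times E\to CX
\]
form a Cauchy sequence, and the $n$th is a $2^{-n}$-equivalence. Their limit is
therefore fine. Corollary~\ref{cor:stable} shows that $CX$ is stable.
\end{proof}

\begin{proposition}\label{prop:factor}
Every retract $X$ of $E$ is stable.
\end{proposition}
\begin{proof}
Put $Y=X\times I\times E$, so that $Y\cong X\times E$. Define two maps from $Y$
onto $CX\times E$ by
\[
 \pi(x,t,e)=(tx,t,e),\qquad \pi'(x,t,e)=\bigl((1-t)x,1-t,e\bigr).
\]
We verify condition (b) of Lemma~\ref{lem:bing} for $\pi$. Together with
Lemma~\ref{lem:cone}, this gives $Y\cong E$.

Let $0<\eps<1/4$ and $\eta>0$. The map $\pi'$ identifies the part $t\le1/2$ of
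$Y$ with a uniform neighbourhood of the $Z$-set $D=\pi'(X\times\{0\}\times E)$ in
$CX\times E\cong E$. A contraction of $X$ to a point $x_0$ gives a homotopy of
$D$ in itself which keeps $e$ fixed. Apply Theorem~\ref{thm:moving} to it with a
small tolerance, and transfer the result to $Y$ by $\pi'$. We obtain a
homeomorphism $k$ of $Y$ which is the identity where $t>\eps$, changes $e$ by at
most $2\eps$, and satisfies
\[
 d\bigl(k(x,0,e),(x_0,0,e)\bigr)\le\eta\qquad(x\in X,\ e\in E).
\]
In particular, $d(\pi k^{-1},\pi)\le2\eps$.

Choose $\tau>0$ such that $d(k(x,t,e),(x_0,0,e))\le2\eta$ for $t\le2\tau$. Suppose
that $\pi y$ and $\pi y'$ are sufficiently close. Either both points have
$t\ge\tau$, or both have $t\le2\tau$. In the first case $d(ky,ky')\le\eta$,
because $\pi$ is an embedding on $\{t\ge\tau\}$. In the second case
$d(ky,ky')\le4\eta+d(e,e')\le5\eta$. Thus $\pi k^{-1}$ is a $5\eta$-map.
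\end{proof}

\begin{theorem}\label{thm:general}
A space is homeomorphic to $E$ if and only if it is injective, embeds in $E$,
and is strongly universal.
\end{theorem}
\begin{proof}
The space $E$ is strongly universal, by the proof of Corollary~\ref{cor:stable}.
Conversely, a space $X$ with the three properties is homeomorphic to a retract
of $E$. By Proposition~\ref{prop:factor}, $X\times E\cong E$. The projection
$X\times E\to X$ is fine, and Theorem~\ref{thm:approximation} applies to it.
\end{proof}

\subsection{The Hilbert ball}

From now on $V_0=\ell_2$. Then $B$ embeds in $E$. Also $E$ embeds in $B$, by
scaling the $n$th coordinate by $2^{-n-1}$. The ball embeds in the unit sphere
$S$ of $\ell_2\oplus_2\R\cong\ell_2$ by $x\mapsto(x/2,\sqrt{1-\norm x^2/4})$. Fix
an embedding $\kappa:E\to S$.

\begin{lemma}\label{lem:ball}
The ball $B$ is strongly universal. Consequently, $B\cong E$.
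\end{lemma}
\begin{proof}
Regard $B$ as the unit ball of $\bigoplus_{l\ge1}\mathcal H_l$, where each
$\mathcal H_l$ is $\ell_2$. For $b\in S$, let $b^{(l)}$ be its copy in
$\mathcal H_l$. Fix $0<\eps<1$ and $\beta>0$. Define maps
$\Lambda:B\times S\to B$ and $\Xi:B\to\ell_2$ by
\[
 \Lambda(x,b)=(1-\eps)x+\eps\sum_{l\ge0}\sqrt{w_l^\beta(x)}\;b^{(l+1)},\qquad
 \Xi(y)=\frac1\eps\sum_{l\ge1}\sqrt{w_l^{\eps^2}(y)}\;y_l .
\]
Both are uniformly continuous, by Lemma~\ref{lem:weights} and the
Cauchy--Schwarz inequality. Note that $\Xi$ does not depend on $\beta$.

Fix $(x,b)$, put $w=w^\beta(x)$, and let $l_0$ be the least index with
$w_{l_0}>0$. In the formula for $\Lambda(x,b)$, replace the term $(1-\eps)x$ by
its projection onto the first $l_0$ summands, and call the result $y$. Then
$y\in B$ and $\norm{y-\Lambda(x,b)}\le\sqrt\beta$. For $l\ge l_0$ we have
$y_{l+1}=\eps\sqrt{w_l}\,b$, and hence $r_{l_0}(y)=\eps^2$. It follows that
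$w^{\eps^2}_l(y)=0$ for $l\le l_0$ and $w^{\eps^2}_{l+1}(y)=w_l$ for $l\ge l_0$.
Therefore $\Xi(y)=b$. We conclude that $\Xi\Lambda(x,b)\to b$ as $\beta\to0$,
uniformly in $(x,b)$.

Let $f:E\to B$ and $\eta>0$. The map $z\mapsto\Lambda(fz,\kappa z)$ is within
$2\eps$ of $f$. Its composite with $\Xi$ tends to the embedding $\kappa$ as
$\beta\to0$, so it is an $\eta$-map when $\beta$ is small. By Baire's theorem,
the embeddings are dense. Theorem~\ref{thm:general} now gives $B\cong E$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ball}]
Truncating the metric at $1$ affects none of the conditions. An injective metric
space is complete, and its image under an embedding in $\ell_2$ is bounded. Thus,
in the presence of (i), condition (ii) says that $X$ embeds in $B$. Since
$B\cong E$, the theorem is a special case of Theorem~\ref{thm:general}.
\end{proof}

\begin{corollary}\label{cor:power}
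Let $Y$ be an injective space. If each of $Y$ and $B$ embeds in the other, then
$Y^\N\cong B$.
\end{corollary}
\begin{proof}
The space $Y^\N$ is injective and embeds in $B^\N\cong B$. A map $B\to Y^\N$ is
approximated by embeddings if we replace one late coordinate by an embedding
$B\to Y$.
\end{proof}

\begin{remark}
No condition in Theorem~\ref{thm:ball} can be omitted. The space $B\times\{0,1\}$
fails only (i), the countable power of the unit ball of $\ell_\infty$ fails only
(ii), and the Hilbert cube fails only (iii).
\end{remark}

\section{The topological groups}\label{sec:groups}

We turn to Theorem~\ref{thm:groups}. Both parts use the fact that $B$ embeds in
the measure algebra $\B$. To see it, let $(\xi_i)$ be independent standard
Gaussian variables on $I$, and send $x\in S$ to the event $\{\sum x_i\xi_i>0\}$.
The symmetric difference of two such events has measure $\pi^{-1}$ times the
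angle between the vectors. So $S$, and hence $B$, embeds in $\B$.

\subsection{Groups of measurable maps}

Let $H$ be a nontrivial second countable locally compact group, with a compatible
left-invariant metric $d\le1$. This metric is complete. We realize $Y=L^0(H)$ on
the square $I^2$, with points $(u,v)$. Its left uniformity is given by the
complete metric $d(g,g')=\int d(g(u,v),g'(u,v))\,du\,dv$.

We follow the scheme by which $\B$ is treated in~\cite{PXY26b}. It uses the
exponential coupling of Angel and Spinka~\cite{AS19}, in the form
of~\cite[Lemma~3.2]{PXY26b}: there is a measurable function
$N:\Delta\times I\to\{0,1,\dots\}$ such that $N(q,\cdot)$ has distribution $q$,
and $N(q,\cdot)\ne N(q',\cdot)$ on a set of measure at most $\norm{q-q'}_1$.

Let $C$ be the set of $f\in L^2(I^2;\ell_2)$ with $\norm{f(u,v)}\le1$ almost
everywhere. It is closed, bounded and convex, and hence injective.

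\begin{lemma}\label{lem:rounding}
For every $\eps>0$ there are maps $\Phi:Y\to C$ and $\Psi:C\to Y$ with
$d(\Psi\Phi,\id_Y)\le12\eps$.
\end{lemma}
\begin{proof}
Let $m$ be a left Haar measure, and let $U$ be a compact identity neighbourhood
contained in the $\eps$-ball. Partition $H$ into Borel sets $(A_n)_{n\ge0}$ of
diameter at most $\eps$. Choose $h_n\in A_n$, or an arbitrary $h_n$ if $A_n$ is
empty. Put $\mu(h)_n=m(hU\cap A_n)/m(U)$. The function $\mu:H\to\Delta$ is
uniformly continuous, because
\[
 \norm{\mu(h)-\mu(h')}_1\le m(U\mathbin{\triangle}h^{-1}h'U)/m(U).
\]
Moreover, $\mu(h)_n>0$ implies $d(h,h_n)\le2\eps$. Put $\Phi(g)=\sqrt{\mu\circ g}$.

For $\xi$ in the unit ball of $\ell_2$, indexed by $n\ge0$, let $q(\xi)\in\Delta$
be the vector $(\xi_n^2)_n$ with the missing mass added at $n=0$. The function $q$
is $4$-Lipschitz, and $q(\sqrt{\mu(h)})=\mu(h)$. For $l\ge1$, let $P_l$ average
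over the dyadic intervals of length $2^{-l}$ in the variable $v$, and put $P_0=0$.
Let $w(f)=w^{\eps^2}(f)$ be the tail weights for the ranges of the projections
$P_l-P_{l-1}$. For $f\in C$, define
\[
 \Psi(f)(u,v)=h_n,\qquad\text{where}\quad
 l=N(w(f),u),\quad n=N\bigl(q(P_lf(u,v)),\,2^lv\bmod1\bigr).
\]
Fix $u$ and $l$. On each dyadic interval of length $2^{-l}$, the function $P_lf$
is constant and $2^lv\bmod1$ is uniformly distributed. Comparing two inputs on the
fibres where they select the same $l$, we get
\[
 d(\Psi f,\Psi f')\le\norm{w(f)-w(f')}_1+4\norm{f-f'}_2 .
\]
Hence $\Psi$ is a map.

Let $f=\Phi(g)$, and put $\bar f=P_lf$, where $l=N(w(f),u)$. The least index $l_0$
in the support of $w(f)$ satisfies $\norm{f-P_{l_0}f}_2\le\eps$. On each $u$-fibre
the error of $P_l$ decreases with $l$, so $\norm{f-\bar f}_2\le\eps$.

Fix $u$ and a dyadic interval of length $2^{-l}$, and let $a$ be the mean of
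$\norm{f-\bar f}$ over that interval. Let $v,v'$ be independent uniform points of
the interval. The index $n$ selected at $v$ has distribution $q(\bar f)$ and is
independent of $v'$. So $\mu(g(u,v'))_n=0$ with probability at most $4a$. The
vectors $f(u,v)$ and $f(u,v')$ have disjoint supports with probability at most
$2a$, since their distance is then $\sqrt2$. Outside these two events,
$d(h_n,g(u,v'))\le2\eps$ and $d(g(u,v'),g(u,v))\le4\eps$. The mean of
$d(\Psi f,g)$ over the interval is therefore at most $6\eps+6a$. Integration gives
$d(\Psi\Phi g,g)\le12\eps$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:groups}(b)]
The maps $\Phi$ for $\eps=1,\frac12,\frac13,\dots$ together embed $Y$ in $C^\N$.
Hence $Y$ embeds in $B$.

For injectivity we use the joining argument of~\cite[Lemma~4.1]{PXY26b}. Embed $Y$
isometrically in the unit ball $Z$ of some $\ell_\infty(\Gamma)$. Extending $\Phi$
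to $Z$ and composing with $\Psi$, we obtain maps $T_n:Z\to Y$ with
$d(T_n|_Y,\id)\le2^{-n}$. Choose radii $\rho_n$, strictly decreasing to $0$, such
that $T_n$ and $T_{n+1}$ differ by at most $2^{2-n}$ on the
$\rho_n$-neighbourhood $Z_n$ of $Y$. Let $\chi_n:Z\to I$ be a map equal to $1$ on
$Z_{n+1}$ and to $0$ outside $Z_n$. Put $S_0=T_0$. Let $S_{n+1}(z)$ agree with
$T_{n+1}(z)$ on the strip $u\le\chi_n(z)$, and with $S_n(z)$ on the rest of $I^2$.
By induction, $S_n$ is a map which equals $T_n$ on $Z_n$. Hence
$d(S_{n+1},S_n)\le2^{2-n}$, and the maps $S_n$ converge to a retraction $Z\to Y$.
So $Y$ is injective.

The functions with values in a fixed two-point set form a copy of $\B$ in $Y$.
Splitting $I^2$ into sets of measure $2^{-n}$ shows that $Y\cong Y^\N$.
Corollary~\ref{cor:power} gives $Y\cong B$.
\end{proof}

\subsection{Perturbations in a finite von Neumann algebra}

Let $M$ be a diffuse finite von Neumann algebra with separable predual. Fix a
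faithful normal tracial state $\tau$, and put $\norm x_p=\tau(|x|^p)^{1/p}$. The
uniformity of $U(M)$ is that of $\norm\cdot_2$. We give the same metric to the
operator-norm unit ball $M_1$. It is a closed bounded convex subset of $L^2(M)$,
and hence injective. Write $a^\natural$ for the centre-valued trace of $a$.

We shall move each $x\in M_1$ towards $U(M)$ by perturbations which are nearly
independent of $x$. The use of elements that are generic for an increasing
sequence of finite sets goes back to Jekel's proof of
contractibility~\cite{Jekel25}, which relies on Popa's approximately free
unitaries. We need only second-order conditions, but we need them uniformly in
$x$.

\begin{lemma}\label{lem:generic}
For every finite $F\subseteq M$ and $\gamma>0$, there is $c\in M$ with
$\norm c_4\le2$ such that
\[
 |\tau(yc)|\le\gamma,\qquad
 |\tau(acbc^*)-\tau(a^\natural b^\natural)|\le\gamma\qquad(a,b,y\in F).
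\]
\end{lemma}
\begin{proof}
We may assume that $F\subseteq M_1$. Dixmier's theorem says that $b^\natural$ lies
in the norm-closed convex hull of the unitary conjugates of $b$;
see~\cite[Section~8.3]{KR86}. Applying it successively to the members of $F$, we
find a finitely valued random unitary $u$ with
$\norm{\mathbb E\,ubu^*-b^\natural}\le\gamma/3$ for $b\in F$.

Since $M$ is diffuse, it contains $N$ orthonormal unitaries for every $N$. Choose
$v$ uniformly among them, and put $\omega=\pm vu$, where the sign is fair and all
choices are independent. Then
$\norm{\mathbb E\,\omega b\omega^*-b^\natural}\le\gamma/3$ for $b\in F$. By Bessel's
inequality, $\mathbb E|\tau(y\omega)|^2\le1/N$ for all $y\in M_1$. Let
$c=n^{-1/2}\sum_{j\le n}\omega_j$, where the $\omega_j$ are independent copies of
$\omega$.

Averaging over the signs gives $\mathbb E|\tau(yc)|^2\le1/N$ and
$\mathbb E\norm c_4^4\le3$. Next,
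\[
 \tau(acbc^*)=\frac1n\sum_j\tau(a\omega_jb\omega_j^*)
             +\frac1n\sum_{j\ne k}\tau(a\omega_jb\omega_k^*).
\]
The first term has variance at most $1/n$, and its mean is within $\gamma/3$ of
$\tau(ab^\natural)=\tau(a^\natural b^\natural)$. The second term has mean square at
most $2/N$, again by the signs and Bessel's inequality. Since $\norm c_4\le2$ with
probability at least $13/16$, Chebyshev's inequality finishes the proof when $n$
and $N$ are large.
\end{proof}

\begin{lemma}\label{lem:selection}
There is an absolute constant $A$ with the following property. For all $K\ge1$ and
$k\in\N$, there is a map $c:M_1^{k+2}\to M_1$ whose value $c$ at
$(a,b,y_1,\dots,y_k)$ satisfies
\begin{equation}\label{eq:selection}
 |\tau(y_ic)|\le AK^{-4}\quad(i\le k),\qquad
 \bigl|\tau(acbc^*)-K^{-2}\tau(a^\natural b^\natural)\bigr|\le AK^{-3}.
\end{equation}
\end{lemma}
\begin{proof}
Put $\gamma=K^{-3}$ and $\gamma_l=2^{-l-1}\gamma$. Decompose the separable Hilbert
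space $L^2(M)^{k+2}$ into lines, and let $w(x)=w^{\gamma^2}(x)$ be the tail weights.
For $l\ge0$, the set $\{x\in M_1^{k+2}:r_l(x)<\gamma^2\}$ lies within $\gamma$ of a
compact set, so it contains a finite $3\gamma$-net. Let $F_l\subseteq M_1$ be the
set of entries of the points in the nets with indices at most $l$.

\step{A generic sequence.}
Choose $c_0,c_1,\dots$ successively by Lemma~\ref{lem:generic}, with
$\norm{c_l}_4\le2$. We require that each of the numbers
\begin{gather*}
 \tau(yc_l),\qquad \tau(ac_lbc_l^*)-\tau(a^\natural b^\natural),\\
 \tau(z^*c_l),\qquad \tau(z^*zz^*c_l),\qquad \tau(azbc_l^*),\qquad \tau(ac_lbz^*)
\end{gather*}
has modulus at most $\gamma_l$, for all $a,b,y\in F_l$ and all
$z=\sum_{j<l}\lambda_jc_j$ with $\lambda_j\in[-1,1]$. After expanding $z$, this is a
finite list of conditions of the kind provided by that lemma.

Let $\lambda$ be a finitely supported real sequence with $\norm\lambda_2\le1$. Put
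$z_l=\sum_{j\le l}\lambda_jc_j$ and $s(\lambda)=\sum_j\lambda_jc_j$. Expanding the
square gives $\norm{s(\lambda)}_2^2\le6$. So $s$ extends to a bounded linear operator
$\ell_2\to L^2(M)$. In the expansion of $\norm{z_{l-1}+\lambda_lc_l}_4^4$, the four
terms linear in $c_l$ contribute at most $4\gamma_l$. By H\"older's inequality, each
of the eleven terms of higher order is at most
$\lambda_l^2(\norm{z_{l-1}}_4^4+16)$. Hence
\[
 \norm{z_l}_4^4+16\le(1+11\lambda_l^2)\bigl(\norm{z_{l-1}}_4^4+16\bigr)+4\gamma_l ,
\]
and therefore $\norm{s(\lambda)}_4^4\le20e^{11}$.

\step{The map.}
Let $P:L^2(M)\to M_1$ be the nearest-point map. If $z\in M$ has polar decomposition
$v|z|$, then $Pz=v\min\{|z|,1\}$. Indeed, for $z'\in M_1$, the real inner product of
$z-v\min\{|z|,1\}$ with $z'-v\min\{|z|,1\}$ is
$\operatorname{Re}\tau((|z|-1)_+(v^*z'-1))\le0$. Define
\[
 c(x)=P\bigl(K^{-1}s(\sqrt{w(x)})\bigr).
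\]
This is a map by Lemma~\ref{lem:weights}.

Fix $x=(a,b,y_1,\dots,y_k)$, and let $l_0$ be the least index in the support of
$w(x)$. By continuity, it suffices to prove \eqref{eq:selection} for $c=P(s/K)$,
where $s=s(\sqrt w)$ and $w\in\Delta$ has finite support in $\{l\ge l_0\}$. Below,
all implied constants are absolute.

For $a',b',y'\in F_{l_0}$, the choice of the $c_l$ gives $|\tau(y's)|\le\gamma$ and
$|\tau(a'sb's^*)-\tau(a'^\natural b'^\natural)|\le3\gamma$. Each entry of $x$ is
within $3\gamma$ of $F_{l_0}$, and $\norm s_4=O(1)$. By H\"older's inequality,
\[
 \tau(y_is)=O(K^{-3}),\qquad \tau(asbs^*)=\tau(a^\natural b^\natural)+O(K^{-3}).
\]
Finally, $|s-Kc|=(|s|-K)_+$. The fourth-moment bound gives
$\norm{s-Kc}_1=O(K^{-3})$ and $\norm{s-Kc}_2=O(K^{-1})$. Replacing $s$ by $Kc$ in the
last display proves \eqref{eq:selection}.
\end{proof}

\subsection{Unitary groups}

The next result is a noncommutative counterpart of the retraction theorem
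of~\cite{PXY26b}.

\begin{proposition}\label{prop:unitary}
There is a map $R:M_1\to U(M)$ such that $R(x)e=xe$ whenever $e$ is a projection
with $ex^*xe=e$. In particular, $R$ is a retraction.
\end{proposition}
\begin{proof}
Starting with $x_1=x\in M_1$, define
\[
 a_n=(1-|x_n^*|)^{1/2},\qquad b_n=(1-|x_n|)^{1/2},\qquad x_{n+1}=x_n+a_nc_nb_n .
\]
Here $c_n$ is the value of the map in Lemma~\ref{lem:selection}, for $K=\sqrt n$ and
$k=n$, at the point $(a_n^2,b_n^2,b_nx_1^*a_n,\dots,b_nx_n^*a_n)$. If $x_n=v|x_n|$ is
the polar decomposition, then
\[
 x_{n+1}=\begin{pmatrix}|x_n^*|^{1/2}&a_n\end{pmatrix}
 \begin{pmatrix}v&0\\0&c_n\end{pmatrix}
 \begin{pmatrix}|x_n|^{1/2}\\ b_n\end{pmatrix}
\]
is a product of contractions. So $x_{n+1}\in M_1$. Multiplication and continuous
functional calculus are uniformly continuous in $\norm\cdot_2$ on bounded sets. Hence
each $x_n$ is a uniformly continuous function of $x$.

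Put $D_n=1-\norm{x_n}_2^2$, so that $D_n\le2\tau(b_n^2)$. Since
$(a_n^2)^\natural=(b_n^2)^\natural$, we have
\[
 \tau\bigl((a_n^2)^\natural(b_n^2)^\natural\bigr)\ge\tau(b_n^2)^2\ge D_n^2/4 .
\]
By \eqref{eq:selection},
\[
 |\tau(x_m^*(x_{n+1}-x_n))|\le An^{-2}\quad(m\le n),\qquad
 \norm{x_{n+1}-x_n}_2^2\ge\frac{D_n^2}{4n}-An^{-3/2}.
\]
It follows that $D_{n+1}\le D_n-D_n^2/(4n)+3An^{-3/2}$.

We claim that $D_n\to0$ uniformly in $x$. Given $\theta>0$, choose $m$ with
$3A\sum_{n\ge m}n^{-3/2}<\theta$. Then choose $m'$ with
$\sum_{m\le n<m'}\theta^2/(4n)>1+\theta$. Since $0\le D_n\le1$, some $n\in[m,m')$ has
$D_n<\theta$. Therefore $D_j<2\theta$ for all $j\ge m'$, which proves the claim.

For $n>m$ we now have
\[
 \norm{x_n-x_m}_2^2\le2-2\operatorname{Re}\tau(x_m^*x_n)
 \le2D_m+2A\sum_{j\ge m}j^{-2}.
\]
So $x_n$ converges uniformly to a map $R(x)\in M_1$ with $\norm{R(x)}_2=1$. Such an
element is unitary. If $ex_n^*x_ne=e$, then $b_ne=0$ and $x_{n+1}e=x_ne$. The
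assertion about $e$ follows by induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:groups}(a)]
If $M$ has a minimal projection, then it has a matrix algebra as a direct summand. So
some $U(n)$ is a retract of $U(M)$. Since $U(n)$ is not contractible, $U(M)$ is not
injective.

Let $M$ be diffuse. By Proposition~\ref{prop:unitary}, $U(M)$ is injective, and it is
a subset of the separable Hilbert space $L^2(M)$. It remains to check condition (iii)
of Theorem~\ref{thm:ball}.

Let $f:B\to U(M)$ be a map. Take a nonzero projection $p$ of small trace, and put
$e=1-p$. The symmetries in a maximal abelian subalgebra of the diffuse algebra $pMp$
form a copy of $\B$. Hence there is an embedding $\iota:B\to U(pMp)$. Define
\[
 f'(z)=R(f(z)e)\,\bigl(e+\iota(z)\bigr)\in U(M).
\]
By Proposition~\ref{prop:unitary}, $f'(z)e=f(z)e$. Thus
$d(f',f)\le2\tau(p)^{1/2}$. Moreover,
\[
 R(f'(z)e)^*f'(z)=e+\iota(z).
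\]
So $\iota(z)$, and hence $z$, is a uniformly continuous function of $f'(z)$. Therefore
$f'$ is an embedding, and Theorem~\ref{thm:ball} gives $U(M)\cong B$.
\end{proof}

\begin{remark}
We do not know whether condition (iii) of Theorem~\ref{thm:ball} is automatic for
nontrivial Polish groups which satisfy (i) and (ii). A positive answer would be the
uniform counterpart of the theorem of Dobrowolski and Toru\'nczyk.
\end{remark}

\end{document}
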